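# Bounded-rank symbolic determinants and Pfaffian graphs in deterministic quasipolynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute, in deterministic quasipolynomial time, the rank of any symbolic matrix $A_0+\sum_i x_iA_i$ in which $A_1,\dots,A_n$ have polylogarithmic rank. The same method gives deterministic quasipolynomial algorithms for identity testing of bounded-read arithmetic formulas, recognition of Pfaffian graphs, shortest two disjoint paths, and shortest even directed cycle.

## 1. Introduction

Caracciolo, Masbaum, Sokal and Sportiello [1] decide whether a 3-uniform hypergraph has a spanning hypertree. They write a signed generating function as a Pfaffian and use the Schwartz–Zippel lemma to find a random non-root. In their matrix, every variable has a coefficient matrix of rank two.

We apply this scheme to other problems and show that bounded rank alone allows the randomness to be removed. We still use the Schwartz–Zippel lemma, but only on polylogarithmically many variables at a time.

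### 1.1 Previous results

A *symbolic matrix* is a matrix $A(x)=A_0+\sum_{i=1}^n x_iA_i$. Its *coefficient rank* is $\max_{i\ge1}\operatorname{rank}A_i$.

- **Edmonds' problem** asks for the rank of $A(x)$. Deterministic polynomial algorithms are known for coefficient rank one and for skew-symmetric matrices of coefficient rank two [2, 3]. They are also known for a further special class of rank two [4], and for testing equality of two determinants of coefficient rank one [5]. The case in which each variable occurs in just two entries is listed as open in [6].
- **Read-$k$ formulas** are arithmetic formulas in which each variable labels at most $k$ leaves. Deterministic polynomial identity tests are known for multilinear formulas with constant $k$ [7] and for $k\le3$ [8]. Kaplan and Shpilka [9] recently solved $k=4$, in characteristic zero or at least five. Before their work no subexponential test was known for $k=4$.
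- **Pfaffian graphs** can be recognized in polynomial time in the bipartite case [10, 11] and in some other special classes. For general graphs, Pant and Singh [12] recently proved membership in coRP.
- **Shortest two disjoint paths** [13] and **shortest even directed cycle** [14, 15] have randomized polynomial algorithms.
- **Minimum-weight perfect matching with a congruence constraint** reduces, for unary weights, to exact matching. For general graphs, a subexponential deterministic algorithm for exact matching is announced in [16].

To my knowledge, no deterministic quasipolynomial algorithm was known for coefficient rank two, for read-5 formulas, or for any of these graph problems on general graphs.

### 1.2 New results

Throughout, $F$ is $\mathbb Q$ or an explicitly given finite field, and $K=F(\tau)$. The variable $\tau$ records weights. For a polynomial $h$ over $K$, let $v(h)$ be the least $\tau$-adic order of its coefficients, with $v(0)=\infty$. This extends to a valuation on rational functions. The input length is $\sigma$, with polynomials in $\tau$ written densely.

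**Theorem 1.** *Fix $r\ge1$. Suppose we are given:*

- *square symbolic matrices $A^{(1)},\dots,A^{(c)}$ over $F[\tau]$, of coefficient rank at most $k$;*
- *a point $x^0\in F^n$ at which they are all nonsingular over $K$;*
- *polynomials $Q_1,\dots,Q_c$ over $F[\tau]$, of degree at most $r$ in $x$ and the entries of a matrix.*

*Put*
$$\Phi=\sum_{j=1}^c \det A^{(j)}\cdot Q_j\big(x,(A^{(j)})^{-1}\big).$$
*Then $v(\Phi)$ can be computed deterministically in time $2^{(ck\log\sigma)^{O(1)}}$. In particular, we can decide whether $\Phi=0$. If the matrices are skew-symmetric and $\operatorname{char}F\neq2$, the determinants may be replaced by Pfaffians.*

**Theorem 2.** *The following problems can be solved deterministically in time $2^{(\log\sigma)^{O(1)}}$. Here $k,\mu\le(\log\sigma)^{O(1)}$, and weights are positive integers given in unary.*

- *(a) Compute the rank of a symbolic matrix over $F$ of coefficient rank at most $k$.*
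- *(b) Decide whether a read-$k$ formula computes zero. The same holds for algebraic branching programs in which each variable occurs on at most $k$ edges.*
- *(c) Decide whether a graph has a Pfaffian orientation, and find one if it does.*
- *(d) Find a minimum-weight cycle with an even number of arcs in a digraph.*
- *(e) Find two vertex-disjoint paths of minimum total weight joining two prescribed terminal pairs in an undirected graph.*
- *(f) Given edge labels in $\mathbb Z_\mu$, find a minimum-weight perfect matching with a prescribed label sum.*

The algorithms are white-box. I do not prove that any of these problems is in P.

### 1.3 Method and credits

If all but $m$ variables are fixed, $\Phi$ depends on the fixed variables through only $\operatorname{poly}(c,k,m)$ parameters. This is the kind of property used in the lower bounds of Nechiporuk and Kalorkoti [17].

We use local search to find a low-dimensional affine subspace on which no relation among these parameters is destroyed by freeing one more coordinate. We then show that $\Phi$ cannot vanish on this subspace unless it is zero. The main new step is Lemma 6. In the unweighted case it says that a relation failing at Taylor order $\nu$ yields, for a slightly larger set of variables, a relation failing at order at most $\nu/2$.

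Several ingredients have precedents. Local search on a rank potential follows Geelen [18]. Substitutions preserving transcendence degree follow [19]. Bounding the support of a leading monomial by a dimension of derivatives follows [20, 21]. The local-to-global argument was suggested by the Noetherianity proofs of Draisma and Eggermont [22].

## 2. Presentations

Hasse derivatives of $h\in K(x)$ are defined by $h(x+y)=\sum_\alpha(\partial^\alpha h)(x)\,y^\alpha$. Write $\mathbf 1_e$ for the $e$-th unit vector.

Let $f,q\in F[\tau,x_1,\dots,x_n]$ with $q\ne0$. A *$(D,\delta,m)$-presentation* of $(f,q)$ assigns to each $S\subseteq[n]$ with $|S|\le m$ a list $\varphi_S$ of $D$ polynomials in $F[\tau,x]$. These polynomials have total degree at most $\delta$, and they include $f$ and $q$. The algebras $\mathcal A_S=K[\varphi_S]$ must satisfy:

- **(P1)** If $S\subseteq S'$, then $\mathcal A_S\subseteq\mathcal A_{S'}[1/q]$.
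- **(P2)** If $e\in S$ and $h\in\mathcal A_S$, then $h(x+w\mathbf 1_e)\in\mathcal A_S[1/q][[w]]$.

It suffices to check both conditions on the generators. All sets $S$ below have size at most $m$.

A *substitution* is a tuple $\ell=(\ell_1,\dots,\ell_n)$ of affine forms in $F[s]$, where $s=(s_1,\dots,s_D)$.

**Theorem 3.** *Suppose we have a $(D,\delta,m)$-presentation and a point $x^0\in F^n$ with $q(x^0)\neq0$. Suppose that for some integer $t$,*
$$2^t\ge(2D+2)(\delta+1),\qquad m\ge t(\lfloor\log_2\delta\rfloor+1).\tag{1}$$
*Assume that each $\varphi_S$ can be evaluated at a point in time polynomial in $\sigma$, $D$ and the bit length of the point. Then we can deterministically find a substitution $\ell$ with*
$$v(f(\ell))=v(f),\qquad v(q(\ell))=v(q),$$
*in time $2^{\operatorname{poly}(D,m,\log n,\log\delta)}\sigma^{O(1)}$. If $F$ is finite, $\ell$ may be defined over an extension of $F$.*

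Let $\ell^e$ be obtained from $\ell$ by replacing $\ell_e$ with a new variable $u$. For every polynomial $h$ we have $v(h(\ell^e))\le v(h(\ell))$. Call $\ell$ **stable** if $q(\ell)\ne0$ and
$$v(h(\ell^e))=v(h(\ell))\qquad\text{for all } S,\ \text{all } h\in\mathcal A_S,\ \text{and all } e\in[n].$$

Section 3 shows that a stable substitution has the property required in Theorem 3. Section 4 shows how to find one.

## 3. Stable substitutions preserve the order

Fix a stable $\ell$. Let $\mathbb L=K(s)$ and $\mathbb L^\circ=\{a\in\mathbb L:v(a)\ge0\}$. We call the elements of $\mathbb L^\circ$ *integral*. Its residue field is $F(s)$. Define subrings of $K(x)$ by
$$B_S=\{g/g':g,g'\in\mathcal A_S,\ g'(\ell)\ne0\},\qquad O_S=\{h\in B_S:h(\ell)\in\mathbb L^\circ\}.$$

For $h\in B_S$, let $\hat h=h(\ell+y)\in\mathbb L[[y_1,\dots,y_n]]$. Let $\operatorname{ord}h$ be the least degree of a monomial whose coefficient in $\hat h$ is not integral, or $\infty$ if there is none. Put
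$$\nu_S=\min_{h\in O_S}\operatorname{ord}h.$$
By the definition of $O_S$, we have $\nu_S\ge1$.

**Lemma 4.** *If $S\subseteq S'$, then $O_S\subseteq O_{S'}$. If $h\in O_S$ and $\operatorname{supp}\beta\subseteq S$, then $\partial^\beta h\in O_S$.*

*Proof.* The first claim follows from (P1) and $q(\ell)\ne0$.

For the second claim, it suffices to treat one coordinate $e\in S$. Write $h=g/g'$, scaled so that $v(g'(\ell))=0$. By (P2), and because $g'$ is a unit of $B_S$, we have $h(x+w\mathbf 1_e)\in B_S[[w]]$.

The change of variable $u=\ell_e+w$ preserves $v$. By stability, $g(\ell+w\mathbf 1_e)$ and $g'(\ell+w\mathbf 1_e)$ therefore have integral coefficients. The constant term of the latter is a unit of $\mathbb L^\circ$. Hence $h(\ell+w\mathbf 1_e)\in\mathbb L^\circ[[w]]$. ∎

**Lemma 5.** *Let $\mathfrak m=\{h\in B_S:h(\ell)=0\}$, which is an ideal of $O_S$. Let $M$ be an $O_S$-module with $\mathfrak mM=0$, and let $\mathfrak d:O_S\to M$ be an $F$-derivation. Then any $g_1,\dots,g_{2D+2}\in O_S$ satisfy a relation*
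$$\sum_i c_i\,\mathfrak d g_i=0$$
*in which all $c_i\in O_S$ and $v(c_i(\ell))=0$ for some $i$.*

*Proof.* Let $E=B_S/\mathfrak m$, a field with $K\subseteq E\subseteq\mathbb L$. The ring $V=O_S/\mathfrak m=E\cap\mathbb L^\circ$ is a discrete valuation ring with uniformizer $\tau$ and fraction field $E$. Let $\kappa\subseteq F(s)$ be its residue field.

*Step 1: $V$ is a localization of a finitely generated $F$-algebra.* Elements with algebraically independent residues are algebraically independent. Hence
$$\operatorname{trdeg}(\kappa/F)\le\operatorname{trdeg}(E/K),\qquad \operatorname{trdeg}(F(s)/\kappa)\le\operatorname{trdeg}(\mathbb L/E).$$
The left sides sum to $D$, and so do the right sides. Thus both inequalities are equalities.

Lift a transcendence basis of $\kappa/F$ to $z_1,\dots,z_d\in V$. Then $E$ is finite over $F(\tau,z)$. By Noether's finiteness theorem, the integral closure $\mathcal C$ of $F[\tau,z]$ in $E$ is a finitely generated $F$-algebra. It is contained in $V$.

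The prime $\mathfrak p=\mathcal C\cap\tau V$ lies over the prime $(\tau)$ of $F[\tau,z]$, so it has height one. Thus $\mathcal C_{\mathfrak p}\subseteq V$ are discrete valuation rings with the same fraction field, and so they are equal.

*Step 2: the module of differentials $\Omega_{V/F}$ has at most $D+1$ generators.* By Step 1 it is finitely generated. There is an exact sequence
$$\tau V/\tau^2V\longrightarrow\Omega_{V/F}\otimes\kappa\longrightarrow\Omega_{\kappa/F}\longrightarrow0.$$
The field $F$ is perfect and $\kappa/F$ is finitely generated, so $\dim_\kappa\Omega_{\kappa/F}=d\le D$. Nakayama's lemma gives the claim.

*Step 3: the relation.* The local ring $B_S$ is a quotient of a localization of a polynomial ring in $D$ variables over $K$. That localization is regular of dimension at most $D$. Hence $\dim_E\mathfrak m/\mathfrak m^2\le D$.

Since $\mathfrak mM=0$, the restriction of $\mathfrak d$ to $\mathfrak m$ is $O_S$-linear and kills $\mathfrak m^2$. So the $V$-module $M_0=\mathfrak d(\mathfrak m)$ is a quotient of $E^D$. The induced derivation $V\to M/M_0$ factors through $\Omega_{V/F}$.

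It follows that all $\mathfrak dg_i$ lie in the image of a $V$-linear map $E^D\oplus V^{D+1}\to M$. Choose preimages. They are $2D+2$ vectors in $E^{2D+1}$, so they are linearly dependent over $E$. Scale a dependence so that the least valuation of its coefficients is zero, and lift the coefficients to $O_S$. ∎

**Lemma 6 (halving).** *If $\nu_S\le\delta$ and $|S|+t\le m$, there is a set $T$ of size $t$ with $\nu_{S\cup T}\le\nu_S/2$.*

*Proof.* Write $\nu=\nu_S$ and choose $h\in O_S$ with $\operatorname{ord}h=\nu$. After multiplying $h$ by a nonnegative power of $\tau$, we may assume that the degree-$\nu$ part of $\hat h$ has valuation $-1$. Let $P\in F(s)[y]$ be the residue of $\tau$ times that part. Let $y^\alpha$ be the lexicographically leading monomial of $P$.

If $|\operatorname{supp}\alpha|\le t$, Lemma 4 gives $\partial^\alpha h\in O_{S\cup\operatorname{supp}\alpha}$. The coefficient of $y^\alpha$ in $\hat h$ would then be integral, which it is not. So we can choose $T\subseteq\operatorname{supp}\alpha$ with $|T|=t$. Put $O=O_{S\cup T}$ and $\nu'=\nu_{S\cup T}$.

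*Many independent derivatives.* Restricting $\alpha$ to the subsets of $T$ gives $2^t$ distinct vectors, each of total degree at most $\delta$. By (1), some $2D+2$ of them have the same total degree $j$. Call these vectors $\beta_i$.

Each coordinate of $\beta_i$ is either $0$ or the corresponding coordinate of $\alpha$. Hence $\partial^{\beta_i}y^\alpha=y^{\alpha-\beta_i}$ in every characteristic, and this is the leading monomial of $\partial^{\beta_i}P$. These monomials are distinct, so
$$\text{the forms }\partial^{\beta_i}P\text{ are linearly independent over }F(s).\tag{2}$$

Put $g_i=\partial^{\beta_i}h\in O$ and $\eta=\nu-j$. The series $\hat g_i$ is integral in degrees below $\eta$. Its degree-$\eta$ part, multiplied by $\tau$, is integral with residue $\partial^{\beta_i}P$. In particular, $\nu'\le\eta$.

*A derivation.* Suppose for contradiction that $2\nu'>\nu$. Let $\mathcal P=\mathbb L[y]/(y)^{\eta+1}$. Let $\mathcal P^\circ$ be its subring of elements with integral coefficients, and let $J=(y)^{\nu'}\mathcal P$. Then $J^2=0$.

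By the definition of $\nu'$, truncated Taylor expansion is a ring homomorphism $O\to\mathcal P^\circ+J$. Define
$$M=J/(J\cap\mathcal P^\circ).$$
Since $J^2=0$, this is a module over $\mathcal P^\circ+J$, and hence over $O$.

For $g\in O$, write the truncation of $\hat g$ as $a+b$ with $a\in\mathcal P^\circ$ and $b\in J$. Let $\mathfrak dg$ be the class of $b$ in $M$. This is well defined. It is an $F$-derivation because $(a+b)(a'+b')=aa'+ab'+a'b$.

If $g(\ell)=0$, then $\tau^{-p}g\in O$ for every integer $p$. The coefficients of $\hat g$ in degrees below $\nu'$ must then all vanish. So the truncation of $\hat g$ lies in $J$, and $gM=0$.

Lemma 5 now gives a relation $\sum_i c_i\mathfrak dg_i=0$ in which some $c_i(\ell)$ is a unit. Each $\mathfrak dg_i$ is represented by the degree-$\eta$ part of $\hat g_i$. On that part, $c_i$ acts by its constant term $c_i(\ell)$. So the degree-$\eta$ part of $\sum_i c_i(\ell)\hat g_i$ is integral. Multiplying by $\tau$ and taking residues gives
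$$\sum_i\overline{c_i(\ell)}\;\partial^{\beta_i}P=0,$$
which contradicts (2). ∎

**Proposition 7.** *Under (1), a stable $\ell$ satisfies $v(f(\ell))=v(f)$ and $v(q(\ell))=v(q)$.*

*Proof.* We always have $v(f(\ell))\ge v(f)$. Suppose the inequality is strict. Then $h=\tau^{-v(f)-1}f$ lies in $O_\emptyset$. Translation by $\ell\in F(s)^n$ preserves $v$, so the polynomial $\hat h$ has valuation $-1$. Thus $\nu_\emptyset\le\delta$.

By (1), we can apply Lemma 6 successively $\lfloor\log_2\delta\rfloor+1$ times. This gives a set $S$ with $\nu_S<1$, which is impossible. The proof for $q$ is identical. ∎

## 4. Finding a stable substitution

Put
$$\Delta=(2\delta D)^D,\qquad R=\binom{\Delta+D}{D},\qquad\Theta=R\delta\Delta+1.$$
Fix a set $C\subseteq F$ of size $(n+1)^mR\delta\Delta+1$. Over $\mathbb Q$, take the smallest nonnegative integers. If $F$ is finite and too small, first pass to an extension found by exhaustive search. This preserves $v$ and the presentation.

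Let $\mathcal H$ be the $F[\tau]$-module of polynomials of degree at most $\Delta$ in $D$ variables. It is free of rank $R$. Let $\mathcal V_S\subseteq\mathcal A_S$ be the $K$-span of $\{H(\varphi_S):H\in\mathcal H\}$. Define
$$\rho_S(\ell)=\dim_F\{H(\varphi_S(\ell))\bmod\tau^\Theta:H\in\mathcal H\},\qquad\rho(\ell)=\sum_S\rho_S(\ell).$$
Define $\rho_S(\ell^e)$ in the same way. Then $0\le\rho_S(\ell)\le\rho_S(\ell^e)\le R\Theta$.

> **Algorithm.** Start with the constant substitution $\ell=x^0$. While possible, replace one form $\ell_e$ by an affine form with coefficients in $C$, in such a way that $\rho$ increases and $q(\ell)$ remains nonzero.

There are at most $(n+1)^mR\Theta$ rounds, with $n|C|^{D+1}$ candidates in each. For a candidate, we find $\varphi_S(\ell)\in F[\tau,s]$ by interpolation. We then compute $\rho_S$ as the rank of an explicit matrix over $F$.

Every coefficient of $\ell$ is zero, lies in $C$, or is a coordinate of $x^0$. So bit lengths do not accumulate, and the running time is as stated in Theorem 3. It remains to prove that the output is stable.

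**Lemma 8.** *Let $\pi$ be a homomorphism of polynomial algebras over a field. Suppose that $\pi(z_1),\dots,\pi(z_d)$ are algebraically independent, that $h\ne0$, and that $h,z_1,\dots,z_d$ are algebraically dependent. Then $\pi(h)\ne0$.*

*Proof.* Take a nonzero relation $P(h,z)=0$. Dividing by a power of the first variable, we may assume $P(0,\cdot)\ne0$. If $\pi(h)=0$, then $P(0,\pi(z))=0$, a contradiction. ∎

For the next two lemmas, fix $\ell$, $e$ and $S$. Let $d\le D$ be the transcendence degree of $\mathcal A_S(\ell^e)$ over $K$. Let $\mathcal W\subseteq F[s,u]$ be the space of residues modulo $\tau$ of the elements of $\mathcal V_S(\ell^e)$ with $v\ge0$. Its elements have degree at most $\delta\Delta$. We use two facts.

1. We have $\binom{\Delta+d}{d}\le\dim_F\mathcal W=\dim_K\mathcal V_S(\ell^e)\le R$. The equality holds because the elements with $v\ge0$ form a saturated lattice over $F[\tau]_{(\tau)}$. The lower bound counts monomials in $d$ algebraically independent generators.
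2. The residues of any $d+1$ elements of $\mathcal A_S(\ell^e)$ with $v\ge0$ are algebraically dependent over $F$. To see this, scale a relation over $K$ to have valuation zero and reduce it modulo $\tau$.

**Lemma 9.** *The following are equivalent.*

- *(i) $\rho_S(\ell)=\rho_S(\ell^e)$.*
- *(ii) The map $u\mapsto\ell_e$ is injective on $\mathcal W$.*
- *(iii) $v(h(\ell))=v(h(\ell^e))$ for all $h\in\mathcal A_S$.*

*Proof.* (iii)⇒(i). The two linear maps that define $\rho_S(\ell)$ and $\rho_S(\ell^e)$ have the same kernel.

(i)⇒(ii). Suppose (ii) fails. After scaling, some $h\in\mathcal V_S$ has $v(h(\ell^e))=\Theta-1$ and $v(h(\ell))\ge\Theta$.

The matrix of $H\mapsto H(\varphi_S(\ell^e))$ over $F[\tau]$ has $R$ columns and entries of degree at most $\delta\Delta$. Its nonzero invariant factors divide a nonzero minor, so they have order at most $\Theta-1$. By the Smith normal form, every vector of order at least $\Theta-1$ in the $K$-span of its columns lies in their span over $F[\tau]_{(\tau)}$.

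After multiplying $h$ by a unit of that ring, we get $h(\ell^e)=H(\varphi_S(\ell^e))$ for some $H\in\mathcal H$. This $H$ lies in the kernel for $\ell$ but not in the kernel for $\ell^e$. The second kernel is contained in the first, so (i) fails.

(ii)⇒(iii). We first find $z_1,\dots,z_d\in\mathcal W$ whose images in $F[s]$ are algebraically independent. There is nothing to do if $d=0$. For $d\ge1$, the image of $\mathcal W$ has dimension at least
$$\binom{\Delta+d}{d}>\frac{\Delta^d}{d!}\ge(2\delta\Delta)^{d-1}\ge(\delta\Delta+1)^{d-1}.$$
This dimension equals the number of distinct leading monomials in the image.

If their exponent vectors spanned a space of dimension less than $d$, projection to some $d-1$ coordinates would be injective on them. There would then be at most $(\delta\Delta+1)^{d-1}$ of them. So $d$ elements of the image have linearly independent leading exponents. Such elements are algebraically independent, and we take their preimages as the $z_i$.

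Now let $h\in\mathcal A_S$. If $h(\ell^e)=0$, both valuations are infinite. Otherwise, scale $h$ so that $v(h(\ell^e))=0$. By Fact 2 and Lemma 8, the residue of $h(\ell^e)$ remains nonzero under $u\mapsto\ell_e$. Hence $v(h(\ell))=0$. ∎

**Lemma 10.** *There is a nonzero polynomial in $a_0,\dots,a_D$, of degree at most $R\delta\Delta$, such that the map $u\mapsto a_0+\sum_ja_js_j$ is injective on $\mathcal W$ at each of its non-roots.*

*Proof.* Treat $a=(a_0,\dots,a_D)$ as indeterminates, and let $\pi:F(a)[s,u]\to F(a)[s]$ be this map. Choose a maximal algebraically independent tuple $z$ in $\mathcal W$. By Fact 2 it has at most $D$ members. We claim that $\pi(z)$ is algebraically independent over $F(a)$.

The $2D+1$ elements $s_1,\dots,s_D,\pi(u),a_1,\dots,a_D$ freely generate the field $F(s,a)$. So $\pi(z),a_1,\dots,a_D$ are algebraically independent over $F$. It remains to show that $a_0=\pi(u)-\sum_ja_js_j$ is transcendental over $E_0=F(\pi(z),a_1,\dots,a_D)$.

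Suppose it is algebraic. The automorphism sending $a_j$ to $a_j+1$ and fixing the other free generators preserves $E_0$. It sends $a_0$ to $a_0-s_j$. So every $s_j$, and then also $\pi(u)$, is algebraic over $E_0$. This is impossible, since $\operatorname{trdeg}(E_0/F)\le2D$. The claim follows.

By Lemma 8, $\pi$ is injective on the $F(a)$-span of $\mathcal W$. The coefficient matrix of the images of a basis of $\mathcal W$ therefore has a nonzero minor of order $\dim\mathcal W\le R$. Its entries have degree at most $\delta\Delta$ in $a$. This minor is the required polynomial. ∎

**Proof of Theorem 3.** Let $\ell$ be the output of the algorithm, and fix $e$. Multiply the polynomials of Lemma 10 over all sets $S$. There are at most $(n+1)^m$ sets, so the product has degree less than $|C|$. By the Schwartz–Zippel lemma, it has a non-root in $C^{D+1}$.

Let $\tilde\ell$ be obtained by using this non-root as the coefficients of the $e$-th form. Since $\tilde\ell^e=\ell^e$, Lemma 9 gives
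$$\rho_S(\tilde\ell)=\rho_S(\ell^e)\ge\rho_S(\ell)\quad\text{for every }S.$$
It also gives $v(q(\tilde\ell))=v(q(\ell^e))<\infty$.

The algorithm did not move to $\tilde\ell$, so $\rho_S(\ell^e)=\rho_S(\ell)$ for every $S$. As $e$ was arbitrary, Lemma 9 shows that $\ell$ is stable. Proposition 7 completes the proof. ∎

## 5. Proof of Theorem 1

First consider one matrix $A$ and one polynomial $Q$. Put $q=\det A$ and $G=A^{-1}$.

By Cramer's rule, we can compute factorizations $\gamma_iA_i=U_iW_i$ over $F[\tau]$, of polynomially bounded degree. Here $\gamma_i\ne0$ is a scalar, $U_i$ has $k$ columns, and $W_i$ has $k$ rows.

For a set $S$, let $U$ be the matrices $U_i$ ($i\in S$) placed side by side, and let $W$ be the matrices $W_i$ stacked. Let $Z$ be a $k|S|\times k|S|$ matrix of new variables. Let $\xi$ be a vector with new variables in the positions of $S$ and zeros elsewhere. Put
$$\Gamma=WGU,\qquad\Psi(\xi,Z)=Q(x+\xi,\;G+GUZWG).$$
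Take as generators:

- the polynomial $q$;
- the entries of $q\Gamma$;
- the coefficients of $q^{2r}\Psi$, viewed as a polynomial in $(\xi,Z)$.

The polynomial $\Psi$ has degree at most $r$ in $(\xi,Z)$, so there are at most $2(km+2)^{2r}$ generators. They lie in $F[\tau,x]$ and have degree $\sigma^{O(1)}$, independently of $m$. They can be evaluated efficiently using the adjugate of $A$.

Condition (P1) holds because every generator for $S$ is also a generator for each $S'\supseteq S$.

For (P2), let $e\in S$, and use primes for values at $x+w\mathbf 1_e$. Then $A'=A+UYW$, where $Y$ is $w/\gamma_e$ times the projection onto block $e$. The determinant lemma and the Woodbury identity give
$$q'=q\det(I+Y\Gamma),\qquad G'=G-GU\,Y(I+\Gamma Y)^{-1}\,WG.$$
Consequently,
$$G'U=GU(I+Y\Gamma)^{-1},\qquad WG'=(I+\Gamma Y)^{-1}WG,\qquad\Gamma'=\Gamma(I+Y\Gamma)^{-1}.$$
It follows that $\Psi'(\xi,Z)=\Psi(\xi+w\mathbf 1_e,\tilde Z)$, where
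$$\tilde Z=(I+Y\Gamma)^{-1}Z(I+\Gamma Y)^{-1}-Y(I+\Gamma Y)^{-1}.$$
The inverses here are power series in $w$ whose coefficients are polynomials over $K$ in the entries of $\Gamma$. This proves (P2).

In the Pfaffian case, add $\operatorname{Pf}A$ as a generator. The ratio $\operatorname{Pf}A'/\operatorname{Pf}A$ is the square root of $\det(I+Y\Gamma)$ with constant term $1$. In characteristic other than two, its coefficients are also polynomials in the entries of $\Gamma$. So (P2) still holds.

For $c$ matrices, concatenate the $c$ lists. Now let $q=\prod_j\det A^{(j)}$ and $f=q^r\Phi$, and append both to each list. They are polynomials. They lie in the algebra generated by the other entries and $1/q$, because $Q(x,G)=\Psi(0,0)$.

We obtain a presentation with $D=O(c(km+2)^{2r})$ and $\delta=\sigma^{O(1)}$. We may assume $c,k\le\sigma$. Then (1) holds for suitable $t=O(\log\sigma)$ and $m=O(\log^2\sigma)$. Theorem 3 yields
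$$v(\Phi)=v(f(\ell))-r\,v(q(\ell))$$
in the claimed time. ∎

If $\Phi\ne0$, we also obtain a point where $f\neq0$ by trying all $s\in C^D$. Each coordinate of this point is either a coordinate of $x^0$ or has bit length bounded independently of $x^0$.

## 6. Proof of Theorem 2

For the optimization problems it suffices to compute the optimal value. An optimal solution is then found by deleting edges one at a time whenever this preserves the value. We may discard loops, and in (c)–(e) we may assume there are no parallel edges or arcs.

### (a) Symbolic rank

If $F$ is finite, fix one extension large enough for all the calls below. Start with $x^0=0$. Choose a largest square submatrix $B$ of $A$ that is nonsingular at $x^0$. It may be empty, with determinant $1$.

A minor obtained by adding one row and one column to $B$ has the form
$$\det B\cdot(a-b^{\mathsf T}B^{-1}b'),$$
where $a$ and the entries of $b,b'$ are affine in $x$. Test each such minor by Theorem 1 with $r=3$.

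If they are all zero, the Schur complement of $B$ is zero, and the size of $B$ is the rank of $A(x)$. Otherwise we obtain a point at which $A$ has larger rank, and we repeat from that point. There are at most $\sigma$ rounds, and bit lengths do not accumulate.

### (b) Bounded-read formulas

Convert the formula into a branching program. A leaf becomes an edge, a product becomes a series composition, and a sum becomes a parallel composition. Each variable then occurs on at most $k$ edges.

Let $X$ be the weighted adjacency matrix of such a program. Then $I-X$ has determinant $1$ and coefficient rank at most $k$. The computed polynomial is an entry of $(I-X)^{-1}$, so Theorem 1 applies.

### (c) Pfaffian graphs

An orientation is *Pfaffian* if all perfect matchings have the same sign in the Pfaffian of the associated skew-symmetric matrix. If there is no perfect matching, every orientation is Pfaffian. Otherwise, find a perfect matching $M_0$.

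Vazirani and Yannakakis [23, Theorem 3.1] construct in deterministic polynomial time an orientation that is Pfaffian if and only if the graph has a Pfaffian orientation. We test this orientation using the identity of Pant and Singh [12], which we recall.

Order the vertices. The sign of a perfect matching $M$ is $(-1)^{\operatorname{rev}M+\operatorname{cr}M}$. Here $\operatorname{rev}M$ counts the edges oriented backwards, and $\operatorname{cr}M$ counts the pairs of edges whose endpoints interleave. Put $\varepsilon=\operatorname{rev}M_0+\operatorname{cr}M_0$.

Work over $\mathbb F_2$. Let $A_{ij}=A_{ji}=x_{ij}$ on edges, with all other entries zero, and let $G=A^{-1}$. By Jacobi's identity, deleting the rows and columns of an even vertex set $I$ leaves the Pfaffian $\operatorname{Pf}A\cdot\operatorname{Pf}G[I]$. Hence
$$\sum_M(\varepsilon+\operatorname{rev}M+\operatorname{cr}M)\prod_{e\in M}x_e=\operatorname{Pf}A\cdot Q,$$
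where
$$Q=\varepsilon+\sum_{ij\text{ backward}}x_{ij}G_{ij}+\sum_{\{ij,ab\}\text{ interleaving}}x_{ij}x_{ab}\,(G_{ij}G_{ab}+G_{ia}G_{jb}+G_{ib}G_{ja}).$$

The left side lists exactly the matchings whose sign differs from that of $M_0$. So the orientation is Pfaffian if and only if $\det A\cdot Q=0$. Apply Theorem 1 with $k=2$ and $r=4$, taking $x^0$ to be the indicator vector of $M_0$.

### (d) Shortest even cycle

We use the cycle-cover encoding of [14, 23], evaluated in characteristic two as in [15]. For a square matrix $B$, put
$$\operatorname{Odd}(B)=\sum_{\pi\text{ odd}}\ \prod_iB_{i,\pi(i)}.$$
Suppose that $B$ is invertible, with inverse $G$. Counting inversions modulo two and using Jacobi's identity gives
$$\operatorname{Odd}(B)=\det B\sum_{i<i',\ j>j'}B_{ij}B_{i'j'}\,(G_{ji}G_{j'i'}+G_{ji'}G_{j'i}).\tag{3}$$
For a symbolic matrix $B$, this has the form required by Theorem 1 with $r=4$.

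Take $B=I+X$, where $X_{ij}=\tau^{w(ij)}x_{ij}$ on arcs and $w$ is the weight function. This matrix is nonsingular at $x=0$. Distinct contributing permutations give distinct monomials. Every odd permutation contains an even cycle, and a single even cycle is an odd permutation. So $v(\operatorname{Odd}(B))$ is the minimum weight of an even cycle.

### (e) Shortest two disjoint paths

We adapt the three-term cancellation of Björklund and Husfeldt [13]. Name the terminals $1,2,3,4$, with required pairing $12|34$. Work over $\mathbb F_2$, and put $X_{ij}=X_{ji}=\tau^{w(ij)}x_{ij}$ on edges.

We form three matrices $B_1,B_2,B_3$ from $X$. Each has two terminals designated as *sources*, with the other two as *sinks*. Each also has two *return arcs*, as listed in the table below. To form the matrix:

1. Put $1$ on the diagonal at every non-terminal.
2. Set the rows of the sinks and the columns of the sources to zero.
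3. Put $1$ at the two return arcs.

| Matrix | Sources | Return arcs | Pairing 12, 34 | Pairing 13, 24 | Pairing 14, 23 |
|---|---|---|---|---|---|
| $B_1$ | 1, 3 | 2→1, 4→3 | 2 | – | 1 |
| $B_2$ | 1, 4 | 3→1, 2→4 | 1 | 2 | – |
| $B_3$ | 1, 2 | 3→1, 4→2 | – | 2 | 1 |

Every contributing permutation uses both return arcs. Delete these arcs and forget all directions. What remains is a *configuration*: two disjoint paths pairing the terminals, together with a cover of the other vertices by loops, doubled edges and cycles of length at least three.

A configuration occurs for $B_j$ exactly when its paths join sources to sinks. If it has $b$ cycles of length at least three, it then comes from $2^b$ permutations, all with the same weight and sign. So only configurations with $b=0$ contribute.

The last three columns of the table give the number of cycles formed by the two paths and the return arcs. A dash means that the pairing does not occur. The sign of a permutation of a fixed set is determined by its number of cycles.

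Each configuration with $b=0$ occurs for exactly two of the matrices. The table shows that its two signs differ precisely for the pairing $12|34$. Therefore
$$\Phi=\operatorname{Odd}(B_1)+\operatorname{Odd}(B_2)+\operatorname{Odd}(B_3)$$
is the sum of the weights of the configurations with pairing $12|34$ and $b=0$. These have distinct monomials, and the lightest use only loops outside the two paths. So $v(\Phi)$ is the optimum.

To make the matrices nonsingular at $x=0$, replace $B_j$ by $B_j+\tau^LI$, where $L$ is one more than the total edge weight. This changes $\Phi$ by a multiple of $\tau^L$. Apply (3) and Theorem 1 with $c=3$, $k=2$ and $r=4$. A result below $L$ is the optimum. Any other result means that the paths do not exist.

### (f) Matchings with a congruence constraint

Let $\lambda$ be the labelling and $b$ the prescribed sum. Choose a finite field of odd characteristic not dividing $\mu$ that contains a primitive $\mu$-th root of unity $\zeta$. Exhaustive search finds one in time $2^{\mu^{O(1)}}$.

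Orient the edges arbitrarily. Let $A^{(j)}$ be the skew-symmetric matrix with edge weights $\zeta^{j\lambda(e)}\tau^{w(e)}x_e$. Then
$$\sum_{j=0}^{\mu-1}\zeta^{-jb}\operatorname{Pf}A^{(j)}=\mu\sum_{M:\ \lambda(M)=b}\pm\,\tau^{w(M)}\prod_{e\in M}x_e,$$
where $M$ ranges over perfect matchings. The order of this polynomial is the optimum.

If the graph has no perfect matching, there is no solution. Otherwise, all $A^{(j)}$ are nonsingular at the indicator vector of any perfect matching. Apply the Pfaffian form of Theorem 1 with $c=\mu$ and $k=2$. ∎
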